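\documentclass[a4paper]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Uniform curvature integrability and complete Calabi-Yau surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\cf}{\emph{cf.} }
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}

\begin{document}
\maketitle

\begin{abstract}
We bound the local $L^2$-norm of the curvature of an Einstein 4-manifold by a local second Betti number, uniformly under collapsing. As consequences, Yau's compactification conjecture holds for complete Calabi-Yau surfaces up to hyperk\"ahler rotation, and the normal crossing Tian-Yau problem has a negative answer.
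\end{abstract}

\section{Introduction}

Let $(M,g)$ be a connected complete Einstein 4-manifold, with $\mathrm{Ric}=\lambda g$ and $|\lambda|\leq 3$. The \emph{energy} of a subset $V\subset M$ is
\[
\E(V)=\frac{1}{8\pi^2}\int_V |\Rm|^2,\qquad |\Rm|^2=\frac14 R_{ijkl}R^{ijkl},
\]
so that $\E(M)=\chi(M)$ when $M$ is closed. The basic a priori bound is

\begin{thm}\cite{CN}
If $\Vol\, B(p,1)\geq v>0$, then $\E(B(p,1))\leq A(v)$.
\end{thm}

\begin{rmk}
The constant must blow up as $v\to 0$, as one sees from Gibbons-Hawking metrics with many centres. With infinitely many centres one obtains complete Ricci-flat K\"ahler surfaces of infinite energy \cite{AKL}.
\end{rmk}

In these examples the energy is carried by many 2-cycles. We show that this is the only way for the energy to be large, however severe the collapsing is. The structure theory of Cheeger-Tian \cite{CT} and Sun-Zhang \cite{SZ} takes an energy bound as its hypothesis. To our knowledge it was not known whether a topological hypothesis suffices, even for Ricci-flat K\"ahler metrics on $\C^2$.

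Our motivation comes from Calabi-Yau degenerations. For a polarised degeneration $X_t$, Li \cite{Li} proved a uniform Skoda estimate, which bounds the Calabi-Yau potentials by $O(|\log|t||)$. This is the right scale for the generic region of $X_t$, where the metric SYZ conjecture has since been proved \cite{Li2}\cite{BL}. It is too coarse to see the metric on the top strata of the central fibre. In a semistable model with trivial canonical bundle, these strata have the form $Y\setminus D$, with $D$ an anticanonical simple normal crossing (snc) divisor, and one hopes to model the metric there on complete Calabi-Yau metrics. This does happen in the degenerations studied in \cite{HSVZ1}\cite{SZ2}. Two questions going back to \cite{Yau}\cite{TY} ask how general the correspondence is.

\begin{itemize}
\item (\emph{Tian-Yau problem}) If $Y$ is Fano and $D\in|-K_Y|$ is snc, does $Y\setminus D$ carry a complete Ricci-flat K\"ahler metric? The answer is yes for smooth $D$ \cite{TY}, and for two proportional components in dimension at least three \cite{CL}. See \cite{CTY} for work towards more components.

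\item (\emph{Yau's compactification conjecture}) Is every complete Calabi-Yau manifold of finite topological type the complement of a divisor in a compact complex manifold?
\end{itemize}

Here a K\"ahler surface is called \emph{Calabi-Yau} if $\omega^2=\Omega\wedge\overline{\Omega}$ for some holomorphic volume form $\Omega$. Then $\Omega$ is parallel, and the metric is hyperk\"ahler. Homology has real coefficients unless stated otherwise.

Both questions will be approached in complex dimension two through the following estimate.

\begin{thm}(Uniform energy estimate)\label{main}
There is a universal constant $C$ with the following property. For $(M,g)$ as above and $p\in M$, let $\beta$ be the rank of $H_2(B(p,2))\to H_2(M)$. Then
\[
\E(B(p,1))\leq \beta+C(1+\beta)^{3/4}.
\]
\end{thm}

The coefficient of $\beta$ is optimal, since the multi-Taub-NUT space with $k+1$ centres has $b_2=k$ and energy $k+1$. In the Ricci-flat case the estimate holds at every scale, and we obtain

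\begin{thm}(Finite energy)\label{finiteenergy}
A complete Ricci-flat 4-manifold $M$ has finite energy if and only if $b_2(M)<\infty$. In that case
\[
|\E(M)-b_2(M)|\leq C(1+b_2(M))^{3/4},
\]
and the curvature decays at least quadratically.
\end{thm}

The classification of gravitational instantons (\cf Theorem \ref{instantons}) now applies with no assumption on curvature or volume growth.

\begin{thm}(Compactification)\label{compactification}
A noncompact complete Calabi-Yau surface with $b_2<\infty$ is either flat, or of type ALE, ALF, ALG, ALH, ALG$^*$ or ALH$^*$. After a hyperk\"ahler rotation, it is the complement of a divisor in a projective surface. In particular, every complete Ricci-flat K\"ahler metric on $\C^2$ is isometric to the Euclidean metric or to a Taub-NUT metric.
\end{thm}

\begin{thm}(Tian-Yau problem)\label{TianYau}
There is a del Pezzo surface $Y$ and an snc divisor $D\in|-K_Y|$, such that $Y\setminus D$ carries no complete Ricci-flat K\"ahler metric. Moreover, the complement of a plane cubic with at worst nodes carries a complete Calabi-Yau metric if and only if the cubic is smooth or a triangle.
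\end{thm}

A more general obstruction is given in Theorem \ref{obstruction}.

\begin{rmk}
The closest earlier work is \cite{CT}. We use its $\epsilon$-regularity theorem, and also its idea of iterating the Chern-Gauss-Bonnet formula on the good choppings of Cheeger-Gromov \cite{CG}, with a gain in the exponent. In \cite{CT} the domains have Euler characteristic zero because they are collapsed, and the boundary is measured by its volume. Under collapsing, volume does not control topology. The new step is to \emph{count} the curvature scales along the boundary with no volume weight. This count is sublinear in the energy, and it controls both the boundary integral and the Betti numbers of the boundary.
\end{rmk}

\begin{rmk}
Our curvature scales play the role of the log scales in \cite{Li}, although the Skoda estimate itself is not used. The $\epsilon$-regularity theorem is special to real dimension four, and we prove nothing about the two questions in higher dimensions. Theorem \ref{compactification} compactifies one of the parallel complex structures, as in \cite{SZ}, and makes no claim about the others. That Taub-NUT occurs on $\C^2$ is due to LeBrun \cite{LeBrun}.
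\end{rmk}

\section{Uniform energy inequality}

In this section $(M,g)$ is as in Theorem \ref{main}, and need not be orientable. The constants $C,C_k,c$ are positive and universal. We fix $p\in M$ and radii $1\leq a<b\leq 2$, and write
\[
\sigma=\frac{b-a}{10},\qquad e(s)=\E(B(p,s)).
\]
The aim is to find a domain between $B(p,a)$ and $B(p,b)$, whose boundary has complexity of order $e(b)^{3/4}$ (\cf Prop. \ref{gooddomain}).

\subsection{Curvature scales}

The following result requires no lower bound on the volume.

\begin{thm}($\epsilon$-regularity \cite[Thm 0.8]{CT})\label{epsreg}
There are universal $\epsilon,C>0$ such that if $s\leq 1$ and $\E(B(x,s))\leq\epsilon$, then $|\Rm|\leq Cs^{-2}$ on $B(x,s/2)$.
\end{thm}

Define
\[
\rho(x)=\sup\{s\in(0,\sigma]:\ \E(B(x,s))\leq\epsilon\}.
\]
This function has the following properties.

\begin{itemize}
\item It is positive, and it is 1-Lipschitz because $B(y,s-d(x,y))\subset B(x,s)$. If $\rho(x)<\sigma$, then $\E(B(x,\rho(x)))=\epsilon$.

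\item On $B(x,\rho(x)/4)$ we have $|\nabla^k\Rm|\leq C_k\rho(x)^{-2-k}$ for all $k$. This follows from Theorem \ref{epsreg} and the interior estimates for the Einstein equation, applied after lifting the metric by the exponential map.

\item Put $r=\kappa\rho$, where $\kappa\leq10^{-4}$ is a small universal constant. Then
\[
P_x:\{|v|<100\}\subset T_xM\to M,\qquad v\mapsto\exp_x(r(x)v)
\]
is a local diffeomorphism. The metric $r(x)^{-2}P_x^*g$ has universal bounds on all derivatives, and is as close to the Euclidean metric in $C^3$ as we wish, by the choice of $\kappa$.
\end{itemize}

The chart $P_x$ maps $\{|v|<s\}$ \emph{onto} $B(x,sr(x))$. It may be very far from injective, and we never use injectivity.

Choose a maximal family of points $x_i\in M$ such that the balls $B(x_i,r_i/5)$ are disjoint, where $r_i=r(x_i)$ and $\rho_i=\rho(x_i)$. We call the balls $B_i=B(x_i,r_i)$ the \emph{curvature scales}, and write $sB_i=B(x_i,sr_i)$. Since $r$ is $\kappa$-Lipschitz, maximality shows that the $B_i$ cover $M$. If $10B_i$ meets $10B_j$, then $\frac12\leq r_j/r_i\leq2$. By Bishop-Gromov comparison, each $10B_i$ therefore meets at most $N_0$ of the others, with $N_0$ universal.

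\begin{lem}(Cutoff functions, \cf \cite{CG})\label{cutoff}
There are smooth functions $\eta_i:M\to[0,1]$, equal to $1$ on $2B_i$ and supported in $4B_i$, with $|\nabla^k\eta_i|\leq C_kr_i^{-k}$.
\end{lem}

\begin{proof}
Let $\zeta\geq 0$ be a smooth radial function on $\R^4$ of integral one, supported in $\{|v|<1/2\}$. Put
\[
\eta_i(x)=\int_{T_xM}\mathbf{1}_{3B_i}(\exp_x(r_iv))\,\zeta(v)\,dv.
\]
Only the derivative bounds need proof. Local isometries commute with exponential maps. Hence on $\{|v|<10\}$ the function $\eta_i\circ P_{x_i}$ is given by the same averaging formula, for the nearly Euclidean metric $r_i^{-2}P_{x_i}^*g$ and the function $\mathbf{1}_{3B_i}\circ P_{x_i}$. For this metric the exponential maps are diffeomorphisms on the support of $\zeta$. After a change of variables, $\eta_i\circ P_{x_i}$ is the integral of a function bounded by $1$ against a kernel with universal $C^k$-bounds.
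\end{proof}

\subsection{Counting the scales on a sphere}

\begin{lem}(Sublinear count)\label{count}
There is $s\in[a+2\sigma,b-2\sigma]$ such that the set
\[
I=I(s)=\{i:\ |d(p,x_i)-s|\leq10r_i\}
\]
satisfies $|I|\leq C\sigma^{-4}(1+e(b))^{3/4}$.
\end{lem}

\begin{proof}
For $s$ in this interval, $I(s)$ is contained in $J=\{i:x_i\in B(p,b-\sigma)\}$. The interval has length $6\sigma$, and a given $i$ belongs to $I(s)$ for a set of $s$ of length at most $20r_i$. The average of $|I(s)|$ is thus at most $C\sigma^{-1}\sum_{i\in J}\rho_i$.

For $k\geq0$, let $J_k$ consist of those $i\in J$ with $\rho_i<\sigma$ and $2^{-k-1}<\rho_i\leq2^{-k}$. We bound $|J_k|$ in two ways.

\begin{itemize}
\item The balls $B(x_i,r_i/5)$ are disjoint and lie in $B(p,2)\subset B(x_i,4)$. By Bishop-Gromov, each has volume at least $c\,2^{-4k}\Vol\,B(p,2)$. Hence $|J_k|\leq C2^{4k}$.

\item The balls $B(x_i,\rho_i)$ lie in $B(p,b)$, and each has energy $\epsilon$. If a point $y$ lies in several of them, then the corresponding disjoint balls $B(x_i,r_i/5)$ lie in $B(y,2^{1-k})$, and each fills a definite fraction of its volume. So the overlap is bounded, and $|J_k|\leq Ce(b)$.
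\end{itemize}

The first argument also shows that at most $C\sigma^{-4}$ indices in $J$ have $\rho_i=\sigma$. Splitting the sum below at $2^{4k}\sim1+e(b)$, we get
\[
\sum_{i\in J}\rho_i\leq C\sigma^{-3}+C\sum_{k\geq0}2^{-k}\min\{2^{4k},1+e(b)\}\leq C\sigma^{-3}+C(1+e(b))^{3/4}.
\]
Since $\sigma\leq 1$, the lemma follows.
\end{proof}

From now on $s$ and $I$ are fixed as in Lemma \ref{count}.

\subsection{Good test function}

We replace the distance sphere by a smooth hypersurface which is regular on every curvature scale. This is a version of the chopping in \cite{CG}. We need more than the statement given there, so we include a proof. The perturbation in finitely many stages is as in \cite{Donaldson}.

\begin{lem}(Quantitative Sard lemma)\label{Sard}
Given $\Lambda,\tau>0$, there is $\delta>0$ with the following property. If $F$ is a function on $\{|v|\leq2\}\subset\R^4$ with $\|F\|_{C^6}\leq\Lambda$, then for some $w\in[-\tau,\tau]$,
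\[
|F+w|+|dF|\geq\delta\quad\text{on }\{|v|\leq1\}.
\]
\end{lem}

\begin{proof}
Otherwise take counterexamples $F_k$ for $\delta=1/k$. A subsequence converges in $C^5$, and every number in $[-\tau,\tau]$ is a critical value of the limit. This contradicts Sard's theorem.
\end{proof}

\begin{lem}(Good test function)\label{testfunction}
There is a smooth function $f$ on $M$ such that
\begin{itemize}
\item $f>0$ on $B(p,a)$, and $f<0$ outside $B(p,b-\sigma)$;
\item $|\nabla^kf|\leq C_kr^{-k}$ for all $k\geq0$;
\item the zero set of $f$ is contained in $\bigcup_{i\in I}B_i$;
\item $|\nabla f|\geq c\,r^{-1}$ on the zero set.
\end{itemize}
\end{lem}

\begin{proof}
Put $\nu_i=1$ if $d(p,x_i)\leq s$, and $\nu_i=-1$ otherwise. We take
\[
f=\sum_i(\nu_i+w_i)\eta_i,\qquad |w_i|\leq\frac12,
\]
with $w_i=0$ for $i\notin I$. The derivative bounds hold for every such choice, by Lemma \ref{cutoff} and the bounded overlap.

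Suppose $k\notin I$, and $\eta_j$ does not vanish identically on $B_k$. Then $d(x_j,x_k)\leq4r_j+r_k\leq9r_k$, so $\nu_j=\nu_k$. Hence $\nu_kf\geq\frac12$ on $B_k$, which gives the third property. Since $11r_k<\sigma$, a scale $B_k$ meeting $B(p,a)$ has $k\notin I$ and $\nu_k=1$. Likewise a scale meeting the complement of $B(p,b-\sigma)$ has $k\notin I$ and $\nu_k=-1$. This gives the first property.

It remains to choose the $w_i$. Divide $I$ into classes $I_1,\ldots,I_{N_0+1}$, so that the balls $10B_i$ within each class are disjoint. We start with all $w_i=0$ and treat one class at a time, writing $f_j$ for the function after $j$ stages. We claim that we can arrange
\begin{equation}\label{transverse}
|f_j|+r|\nabla f_j|\geq\delta_j\quad\text{on }B_i,\quad\text{for all }i\in I_1\cup\ldots\cup I_j,
\end{equation}
with universal $\delta_j>0$. For $j=0$ this is vacuous, and we set $\delta_0=1$.

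Assume (\ref{transverse}) for $j$. Any choice of $|w_i|\leq\tau$ for $i\in I_{j+1}$ changes the left side by at most $C\tau$. Fix a universal $\tau\leq\frac12$ with $C\tau\leq\delta_j/2$. For each $i\in I_{j+1}$, choose $w_i$ by applying Lemma \ref{Sard} to $f_j\circ P_{x_i}$, whose $C^6$-norm is universally bounded. Since $f_{j+1}=f_j+w_i$ on $2B_i$, we obtain (\ref{transverse}) for $j+1$. After $N_0+1$ stages we have the last property.
\end{proof}

Thus $Z=\{f\geq0\}$ is a compact domain with smooth boundary $\Sigma=\{f=0\}$, which may be empty or disconnected.

\subsection{Local boundary estimate}

\begin{lem}(Bounded geometry on each scale)\label{localboundary}
For $i\in I$, the second fundamental form and the 3-dimensional volume of $\Sigma$ satisfy
\[
|\mathrm{II}|\leq Cr_i^{-1}\ \text{ on }\Sigma\cap B_i,\qquad\Vol(\Sigma\cap B_i)\leq Cr_i^3.
\]
For each $\theta\in(0,1)$, the set $\Sigma\cap B_i$ is covered by at most $C(\theta)$ subsets of $\Sigma$ whose intrinsic diameter is at most $\theta r_i$.
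\end{lem}

\begin{proof}
The first bound follows from $|\mathrm{II}|\leq|\nabla^2f|/|\nabla f|$. For the rest, consider $\tilde\Sigma=P_{x_i}^{-1}(\Sigma)$. It is the zero set of $F=f\circ P_{x_i}$, where $\|F\|_{C^2}\leq C$ and $|dF|\geq c$ along $\tilde\Sigma$.

By the implicit function theorem there is a universal $\theta_0>0$ with the following property. Take a point of $\tilde\Sigma\cap\{|v|\leq1\}$, and the Euclidean cylinder centred there, with axis along $\nabla F$ and with radius and half-height $\theta'\leq\theta_0$. Inside this cylinder, $\tilde\Sigma$ is a graph of slope at most one over a 3-disc. A maximal $\theta'/2$-separated subset of $\tilde\Sigma\cap\{|v|\leq1\}$ has at most $C\theta'^{-4}$ points, and the graphs around these points cover that set.

The images of these graphs under $P_{x_i}$ cover $\Sigma\cap B_i$. Each image has volume at most $C(\theta'r_i)^3$ and intrinsic diameter at most $C\theta'r_i$. Take $\theta'=\theta_0$ for the volume bound, and $\theta'=\min\{\theta_0,\theta/C\}$ for the covering.
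\end{proof}

\begin{cor}(Gauss-Bonnet error)\label{GaussBonnet}
$|\chi(Z)-\E(Z)|\leq C|I|$.
\end{cor}

\begin{proof}
For an Einstein metric, the interior term in the Chern-Gauss-Bonnet formula is $\E(Z)$. The boundary term is at most
\[
C\int_\Sigma\left(|\Rm||\mathrm{II}|+|\mathrm{II}|^3\right)
\]
in absolute value. By Lemma \ref{localboundary}, each $B_i$ with $i\in I$ contributes at most $C$.
\end{proof}

\subsection{Topology of the boundary}

\begin{lem}(Betti numbers)\label{Betti}
$b_k(\Sigma)\leq C|I|$ for all $k$.
\end{lem}

\begin{proof}
The smooth function $\tilde r=\sum_ir_i\eta_i$ is comparable to $r$, and $|\nabla^k\tilde r|\leq C_kr^{1-k}$. Equip $\Sigma$ with the metric $h=\tilde r^{-2}g|_\Sigma$. The Gauss equation and the formula for a conformal change show that $h$ has universally bounded sectional curvature. By Lemma \ref{localboundary}, $\Sigma$ is covered by at most $C|I|$ sets of $h$-diameter less than one.

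We now use the heat kernel form of the Bochner technique (\cf \cite{Berard}). The Hodge Laplacian $\Delta_k$ on $k$-forms differs from $\nabla^*\nabla$ by a universally bounded endomorphism. By Kato's inequality \cite{HSU}, its heat kernel at time one is dominated by a constant times the scalar heat kernel $H(1,x,y)$. The Li-Yau estimate \cite{LY} gives $H(1,x,x)\leq C/\Vol_hB_h(x,1)$, using only the lower Ricci bound. Therefore
\[
b_k(\Sigma)\leq\mathrm{Tr}\,e^{-\Delta_k}\leq C\int_\Sigma\frac{d\Vol_h(x)}{\Vol_hB_h(x,1)}.
\]
A set of diameter less than one lies in the unit ball around each of its points, so it contributes at most $1$ to the last integral.
\end{proof}

\begin{prop}(Good domain)\label{gooddomain}
Put $N=(b-a)^{-4}(1+e(b))^{3/4}$. There is a compact smooth domain $Z$ with $B(p,a)\subset Z\subset B(p,b)$, such that
\[
|\chi(Z)-\E(Z)|\leq CN,
\]
and for every $k$,
\[
b_k(Z)\leq\mathrm{rank}\big(H_k(Z)\to H_k(M)\big)+CN.
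\]
\end{prop}

\begin{proof}
We have $|I|\leq CN$ by Lemma \ref{count}, so the first inequality is Cor. \ref{GaussBonnet}. By excision, the natural map $H_k(Z)\to H_k(Z,\Sigma)$ factors as
\[
H_k(Z)\to H_k(M)\to H_k(M,M\setminus\mathrm{int}\,Z)\simeq H_k(Z,\Sigma).
\]
The kernel of $H_k(Z)\to H_k(M)$ is therefore contained in the image of $H_k(\Sigma)$. Now apply Lemma \ref{Betti}.
\end{proof}

\subsection{Uniform energy estimate}

\begin{proof}[Proof of Theorem \ref{main}]
Take $Z$ from Prop. \ref{gooddomain}. The rank of $H_k(Z)\to H_k(M)$ is at most $1$ for $k=0,4$, and at most $\beta$ for $k=2$. Since $N\geq 1$,
\[
\chi(Z)\leq b_0(Z)+b_2(Z)+b_4(Z)\leq\beta+CN.
\]
As $e(a)\leq\E(Z)$, we conclude that
\begin{equation}\label{iterate}
e(a)\leq\beta+C(b-a)^{-4}(1+e(b))^{3/4},\qquad1\leq a<b\leq2.
\end{equation}

Apply this to consecutive terms of the sequence $a_j=2-2^{-j-1}$, $j\geq 0$. Young's inequality gives
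\[
e(a_j)\leq\beta+C2^{16j}+2^{-20}e(a_{j+1}).
\]
Multiply by $2^{-20j}$ and sum over $j$. The remainder tends to zero because $e(a_j)\leq e(2)<\infty$, so $e(3/2)\leq2\beta+C$. One more application of (\ref{iterate}), with $a=1$ and $b=3/2$, proves the theorem.
\end{proof}

\section{Application to complete Calabi-Yau surfaces}

\subsection{Finite energy}

\begin{proof}[Proof of Theorem \ref{finiteenergy}]
Energy is scale invariant, and the previous section applies to $R^{-2}g$ for every $R>0$. If $b_2(M)<\infty$, then letting $R\to\infty$ in Theorem \ref{main} gives
\begin{equation}\label{upper}
\E(M)\leq b_2(M)+C(1+b_2(M))^{3/4}.
\end{equation}

Conversely suppose $\E(M)<\infty$. We first note that $b_1(M)$ and $b_3(M)$ are universally bounded. Finitely generated subgroups of $\pi_1(M)$ have polynomial growth of degree at most four \cite{Milnor}, so $b_1(M)\leq4$. By the splitting theorem $M$ has at most two ends. If $M$ is orientable, then $H_3(M)\simeq H^1_c(M)$ has dimension at most $b_1(M)+2\leq 6$. The nonorientable case follows by transfer from the double cover.

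Apply Prop. \ref{gooddomain} to $R^{-2}g$, with $a=1$ and $b=2$. We obtain a domain $Z\supset B_g(p,R)$ with
\[
b_2(Z)\leq\chi(Z)+b_1(Z)+b_3(Z)\leq\E(M)+C(1+\E(M))^{3/4}.
\]
Every finite dimensional subspace of $H_2(M)$ comes from $H_2(Z)$ once $R$ is large, so $b_2(M)$ obeys the same bound. Together with (\ref{upper}), this proves the equivalence and the inequality.

Finally, if $d=d(p,x)$ is large, then $\E(B(x,d/2))\leq\epsilon$. After rescaling, Theorem \ref{epsreg} gives $|\Rm|(x)\leq Cd^{-2}$.
\end{proof}

\subsection{Compactification}

A \emph{gravitational instanton} is a noncompact complete hyperk\"ahler 4-manifold of finite energy. The flat ones are the quotients $\R^{4-k}\times T^k$ by translations, with $k\leq 3$. For a suitable parallel complex structure, these are $\C^2$, $\C\times\C^*$, or the product of an elliptic curve with $\C$ or $\C^*$. The others are described by the following theorem. Its first assertion is due to Sun-Zhang \cite{SZ}, and the remaining items collect work of several authors.

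\begin{thm}\label{instantons}
A non-flat gravitational instanton has exactly one end, which is of type ALE, ALF, ALG, ALH, ALG$^*$ or ALH$^*$. The end is diffeomorphic to $L\times(0,\infty)$ for a closed 3-manifold $L$. Moreover:
\begin{itemize}
\item In the ALE case $L=S^3/\Gamma$, and in the ALF case $L$ is a circle bundle over $S^2$ or $\mathbb{RP}^2$. These instantons have $b_1=0$, and are quasi-projective for some parallel complex structure. The ALF instantons for which $L$ fibres over $S^2$ are the multi-Taub-NUT spaces \cite{Kronheimer}\cite{Minerbe}\cite{CC}.

\item In the other four cases $L$ is finitely covered by a torus or a Heisenberg nilmanifold. For some parallel complex structure, the instanton is the complement of a fibre in a rational elliptic surface \cite{CC}\cite{CV}\cite{HSVZ2}\cite{CJL}.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{compactification}]
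By Theorem \ref{finiteenergy} the surface is a gravitational instanton. The first two assertions follow from Theorem \ref{instantons} and the list of flat cases.

A complete Ricci-flat K\"ahler metric on $\C^2$ is Calabi-Yau, since the canonical bundle is flat and $\C^2$ is simply connected. Suppose the metric is not flat. As $\C^2$ is simply connected at infinity, $\pi_1(L)$ is trivial. The ALE case with $\Gamma=1$ is excluded by the equality case of Bishop-Gromov. So the metric is ALF with $L$ fibred over $S^2$, hence multi-Taub-NUT. It has a single centre because $b_2=0$.
\end{proof}

\subsection{The Tian-Yau problem}

Let $Y$ be a smooth rational projective surface, and let $D=D_1+\ldots+D_k$ be a reduced curve with complement $U$. There is an exact sequence
\[
H_2(Y,\Z)\to\Z^k\to H_1(U,\Z)\to0,
\]
where the first map is intersection with the $D_i$. Thus $H_1(U,\Z)$ is finite exactly when the classes of the $D_i$ are linearly independent. This holds for the components of one fibre of an elliptic fibration. So Theorem \ref{instantons} and the list of flat cases have two topological consequences:

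\begin{itemize}
\item The fundamental group at infinity of any end of a gravitational instanton is virtually nilpotent.
\item A gravitational instanton with $b_1>0$ is flat, and has Euler characteristic zero.
\end{itemize}

Now let $D\in|-K_Y|$ be a cycle of rational curves, where a single nodal curve is allowed. The top strata of a maximal degeneration of K3 surfaces, in a Kulikov model, have this form.

\begin{thm}(Obstruction)\label{obstruction}
Let $U=Y\setminus D$ be as above.
\begin{enumerate}
\item If $|\det(D_i\cdot D_j)|\geq5$, then $U$ carries no complete Ricci-flat K\"ahler metric.
\item If the classes of the $D_i$ are linearly dependent and $\chi(U)\neq0$, then $U$ carries no complete Calabi-Yau metric.
\end{enumerate}
\end{thm}

\begin{proof}
The surface $U$ is the interior of a compact manifold, whose boundary $L$ is the link of $D$. So $U$ and its finite covers have finite Betti numbers. By Theorem \ref{finiteenergy}, any complete Calabi-Yau metric on one of them is a gravitational instanton. In the second case $b_1(U)>0$ and $\chi(U)\neq0$, so no such metric exists on $U$.

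Consider the first case. Removing small discs around the nodes from the normalisation of $D_i$ leaves an annulus. Hence $L$ is a cyclic union of copies of $T^2\times[0,1]$, namely a torus bundle over the circle, with some monodromy $A\in SL(2,\Z)$. We compute its homology first from this bundle structure, and then from the exact sequence of a regular neighbourhood of $D$ relative to $L$:
\[
\Z\oplus\mathrm{coker}(A-1)\simeq H_1(L,\Z)\simeq\Z\oplus\mathrm{coker}(D_i\cdot D_j).
\]
It follows that $|2-\mathrm{tr}A|=|\det(D_i\cdot D_j)|\geq5$, so $|\mathrm{tr}A|\geq3$. Thus $\pi_1(L)=\Z^2\rtimes_A\Z$ has exponential growth, and none of its finite index subgroups is virtually nilpotent.

Suppose $U$ has a complete Ricci-flat K\"ahler metric. The holonomy of the flat bundle $K_U$ is a character of $H_1(U,\Z)$. This group is finite, because the intersection matrix is nondegenerate. So some finite cover of $U$ has a parallel holomorphic volume form, and is a gravitational instanton. The fundamental group at infinity of each of its ends has finite index in $\pi_1(L)$, which is a contradiction.
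\end{proof}

\begin{proof}[Proof of Theorem \ref{TianYau}]
An irreducible nodal plane cubic has self-intersection $9$. By Theorem \ref{obstruction}, its complement $U$ carries no complete Ricci-flat K\"ahler metric. Let $Y$ be the blow up of $\mathbb{CP}^2$ at the node, which is a del Pezzo surface. The exceptional curve and the strict transform of the cubic are smooth, and meet transversely at two points. Their sum $D$ is an anticanonical snc divisor, and $Y\setminus D=U$. This proves the first assertion.

There are three other kinds of plane cubics with at worst nodes. For a conic and a transverse line, the two classes are linearly dependent and $\chi(U)=1$, so Theorem \ref{obstruction} excludes a complete Calabi-Yau metric. For a smooth cubic such a metric exists by \cite{TY}. For a triangle the complement is $(\C^*)^2$, which has a flat one.
\end{proof}

\end{document}
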